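\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\be}{\mathbf{e}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[The critical exponent of maximal operators]{Testing on ellipsoids and boundedness of maximal operators associated to hypersurfaces in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize, up to its endpoint, the range of $L^p$-boundedness of the maximal operator associated to the dilates of a hypersurface in $\R^3$. The surface may be any smooth surface of finite type, or the graph of $c+f$ with $f$ mixed homogeneous and of finite type away from the origin. Nothing is assumed about its height or its position relative to the origin. If the $L^{p_0}$-inequality holds for characteristic functions of ellipsoids, then the operator is bounded on $L^p$ for all $p>p_0$. For $p_0\ge2$ it suffices to test on slabs. As applications, we prove the formula for the critical exponent conjectured by Buschenhenke, Ikromov and M\"uller for their exceptional class of analytic surfaces, and we show that $p>2$ suffices near every non-transversal point of an analytic surface.
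\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a hypersurface in $\R^3$ with surface measure $d\sigma$, let $\psi\ge0$ be a smooth compactly supported density, and put $d\mu=\psi\,d\sigma$. Writing $\mu_t$ for the image of $\mu$ under $y\mapsto ty$, we consider
\[
Mg(x):=\sup_{t>0}|\mu_t*g(x)|=\sup_{t>0}\Bigl|\int_S g(x-ty)\psi(y)\,d\sigma(y)\Bigr|.
\]
Let $p_c$ be the infimum of all $p$ for which $M$ is bounded on $L^p(\R^3)$. For the sphere, E.M. Stein \cite{St} proved that $p_c=3/2$. For degenerate surfaces, C.D. Sogge and Stein \cite{SS} obtained non-sharp bounds by damping. A. Iosevich and E. Sawyer \cite{IS} found the sharp bounds with $p>2$ for convex surfaces of finite line type, in terms of contact with hyperplanes.

I.A. Ikromov, M. Kempe and D. M\"uller \cite{IKM05} treated graphs of $c+f$, where $f$ is mixed homogeneous with weight $\kappa\ne(1,1)$ and has a Hessian determinant of finite order of vanishing. They proved boundedness for $p>h$ when the height $h$ is at least $2$. This is sharp for $c\neq0$, and the case $h<2$ was left open.

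Most later work assumes that $S$ is \emph{transversal}, i.e.\ that its affine tangent planes avoid the origin. Then the critical exponent near a point of height $h\ge2$ is $h$ \cite{IKM10}. For analytic surfaces with $h<2$ it was computed in \cite{BDIM19} and \cite{BIM}, except for a class $\mathcal A^e$. For this class S. Buschenhenke, Ikromov and M\"uller \cite{BIM} conjectured a formula, which has been confirmed for a prototypical surface \cite{BDIM25}. They also conjectured that $p_c$ is always governed by the contact of $S$ with ellipsoids.

Less is known without transversality. E. Zimmermann \cite{Z} showed that $p>2$ suffices for a small piece of an analytic surface around the origin. Sharp exponents for classes of mixed homogeneous graphs were found by W. Li and H. Wang \cite{LW24,LW26}, and by Buschenhenke, Li, M\"uller and Wang \cite{BLMW}.

\smallskip
To state our results, call $S$ of \emph{finite type} at a point if it does not have infinite order contact with its tangent plane there. We allow two situations.
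\begin{itemize}
\item[(A)] $S$ is smooth and of finite type, and $\psi\in C_0^\infty(S)$.
\item[(B)] $S$ is the graph of $c+f$, where $c\in\R$ and $f(r^{\kappa_1}x_1,r^{\kappa_2}x_2)=rf(x)$ for $r>0$, with $\kappa_1,\kappa_2>0$. The graph is smooth and of finite type over $\R^2\setminus\{0\}$, and $\psi\in C_0^\infty(\R^3)$.
\end{itemize}
Put $M_0g:=\sup_{1\le t\le2}|\mu_t*g|$ and
\[
\sE_p(\mu):=\sup_E\frac{\|M_0\one_E\|_p}{\|\one_E\|_p},\qquad
\sH_p(\mu):=\sup\ \mu\{|\omega\cdot y-\tau|\le\eta\}\Bigl(1+\frac{|\tau|}\eta\Bigr)^{1/p}.
\]
Here $E$ runs through the ellipsoids centred at $0$, and $\omega\in S^2$, $\tau\in\R$, $\eta>0$. Ellipsoids of thickness comparable to $\eta$ and very large diameter show that $\sH_p\lesssim\sE_p$. So both quantities are finite if $M$ is bounded on $L^p$.

\begin{thm}\label{main}
Assume (A) or (B), and let $1\le p_0<\infty$. If $\sE_{p_0}(\mu)<\infty$, then $M$ is bounded on $L^p(\R^3)$ for every $p>p_0$. If $p_0\ge2$, it suffices that $\sH_{p_0}(\mu)<\infty$. In particular,
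\[
p_c=\inf\{p\ge1:\sE_p(\mu)<\infty\}.
\]
\end{thm}

We give two explicit applications. Let $\phi$ be analytic near $0\in\R^2$, with Newton principal part $c_1x_2^2+c_2x_1^n$, where $c_1c_2\neq0$ and $n\ge4$. By \cite[Section 1.2]{BIM}, $\phi$ belongs to $\mathcal A^e$ if an analytic change of coordinates $x_1=x_1(y_1,y_2)$, $x_2=y_2$ turns it into
\begin{equation}\label{exc}
\phi_0(y_2)+c_3y_1^n+c_4y_1y_2^k+\dots,\qquad c_3c_4\ne0,\quad k\ge2 .
\end{equation}
The dots stand for terms of higher degree with respect to the weights for which $y_1^n$ and $y_1y_2^k$ have degree one. The effective multiplicity of $\phi$ is then $n_e=n-(n-1)/k$.

\begin{thm}\label{excthm}
Let $S$ be the graph of $1+\phi$ with $\phi\in\mathcal A^e$. If $\psi$ is supported sufficiently close to $(0,0,1)$ and is positive there, then
\[
p_c=\max\Bigl\{\frac32,\frac{2n_e}{n_e+1}\Bigr\}.
\]
\end{thm}

\begin{thm}\label{nontr}
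Let $S$ be analytic and of finite type, and suppose that the affine tangent plane at $y^0\in S$ contains the origin. If $\psi$ is supported sufficiently close to $y^0$, then $M$ is bounded on $L^p$ for every $p>2$.
\end{thm}

{\bf Remarks.} a) Case (B) includes all surfaces of \cite{IKM05}. Theorem \ref{main} removes the restrictions $h\ge2$ and $\kappa\neq(1,1)$, weakens the assumption on the Hessian, and is sharp for every $c$ and $\psi$. It establishes the ellipsoid principle of \cite{BIM} in $\R^3$, with $\sE_p$ in place of the related integral used there, and without transversality.

b) Theorem \ref{excthm} is the remaining case of \cite[Conjecture 1]{BIM} for analytic surfaces. The inequality $p_c\ge\max\{\dots\}$ is proved in \cite{BIM}. With \cite{IKM10,BDIM19,BIM}, the critical exponent is now explicit at every transversal point of an analytic surface. Theorem \ref{nontr} extends Zimmermann's theorem, which is the case $y^0=0$.

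c) We do not decide what happens at $p=p_c$, and we do not express $p_c$ through Newton polyhedra in general.

d) The use of the Guth--Wang--Zhang theorem \cite{GWZ} for oscillatory multipliers near a cone is due to Buschenhenke, Dendrinos, Ikromov and M\"uller \cite{BDIM25}. Our splitting of the square function follows \cite[Lemma 1.4]{GWZ}, and orthogonality in time also plays a role for the helical maximal function \cite{BGHS}. The use of o-minimality for oscillatory integrals is inspired by \cite{BGZZ}. The main new step is to decompose the Fourier transform of the measure into pieces whose operator bounds can be matched by a single ellipsoid, without classifying singularities.
\medskip

Section \ref{red} reduces Theorem \ref{main} to an estimate at one scale, and Section \ref{aux} collects some lemmas. In Section \ref{osc} we decompose the multiplier and estimate the pieces. Section \ref{sharp} shows that these estimates are dominated by the testing constants. Theorems \ref{excthm} and \ref{nontr} are proved in Section \ref{expl}.

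\section{Preliminary reductions}\label{red}

Throughout, $\lambda\ge2$, and $A\lessapprox B$ means that $A\le C_\eps\lambda^\eps B$ for every $\eps>0$. The letter $\alpha$ denotes positive constants which may change from line to line. We write $y=(y',y_3)$.

The measure $\mu$ is a sum of \emph{patches}, boundedly many for each $j\ge0$. A patch is the image of $|w_j(u)|\,du$ under
\[
\Sigma_j(u)=y_j+A_j(u,\phi(u)),\qquad w_j=\chi\cdot(\psi\circ\Sigma_j)\,\partial_1\Sigma_j\wedge\partial_2\Sigma_j .
\]
Here $\chi\ge0$ is a cut-off to a small square, and $(\chi,\phi)$ is one of finitely many pairs, with $\phi$ smooth and of finite type. In case (A) there are finitely many patches. In case (B) we decompose dyadically, with $\phi=f$, $y_j=(0,0,c)$ and $A_j=\operatorname{diag}(2^{-j\kappa_1},2^{-j\kappa_2},2^{-j})$. In both cases $\Sigma_j$ and $2^{\alpha j}w_j$ are bounded in $C^\infty$, and $\|A_j^{-1}\|\lesssim2^{Cj}$.

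Let $\varphi_\lambda(x):=\lambda^3(1+\lambda|x|)^{-4}$ and $M_\lambda g:=M_0(\varphi_\lambda*|g|)$.

\begin{prop}\label{removal}
If $\|M_\lambda\|_{p_0\to p_0}\lessapprox1$, then $M$ is bounded on $L^p$ for all $p>p_0$.
\end{prop}

\begin{proof}
Let $\beta_\lambda$, with $\lambda$ dyadic, be the kernels of a Littlewood--Paley decomposition. Put $M^\lambda_ig:=\sup_{2^i\le t\le2^{i+1}}|(\mu*\beta_\lambda)_t*g|$. We claim that
\begin{equation}\label{decay}
\|M_0^\lambda\|_{p\to p}\lesssim\lambda^{-\alpha},\qquad p_0<p<\infty .
\end{equation}
We may assume that on each patch some derivative $\partial_2^n\phi$, $n\ge2$, has no zeros. Let $\varkappa$ be a small negative power of $\lambda$. Cut the patches with $2^{-j}\ge\varkappa$ smoothly into squares whose side is a small multiple of $\varkappa$. Let $\mu'$ be the sum of the pieces on which $|\partial_2^2\phi|\ge\varkappa$. Then $\mu-\mu'$ is positive and has mass $O(\varkappa^\alpha)$. The contributions of $\mu'$ and $\mu-\mu'$ to $M_0^\lambda$ are both dominated by $M_\lambda$. By interpolation, it suffices to bound the first of them by $\lambda^{-\alpha}$ on $L^4$.

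We use the local smoothing theorem of \cite{MSS}. For a plane curve with non-vanishing curvature, the averages at frequency $\lambda$ map $L^4(\R^2)$ to $L^4(\R^2\times[1,2])$ with norm $O(\lambda^{-1/4-\alpha})$, uniformly over compact families of curves and densities. Translating the curve does not change this norm. In the coordinates $A_j^{-1}y$, a piece of $\mu'$ is a superposition of the plane curves $u_1=\mathrm{const}$. Affine maps of distortion $O(\varkappa^{-C})$ take these into a compact family. Integration by parts in $u$ shows that only frequencies with $|\xi_3|\ge\varkappa^C\lambda$ matter. Hence
\[
\|(\mu'*\beta_\lambda)_t*g\|_{L^4(\R^3\times[1,2])}\lesssim\varkappa^{-C}\lambda^{-1/4-\alpha}\|g\|_4 .
\]
A $t$-derivative costs a factor $\lambda$, so Sobolev's inequality gives \eqref{decay}.

Now $Mg\lesssim M_{HL}g+\sum_\lambda\sup_iM_i^\lambda g$, where $M_{HL}$ is the Hardy--Littlewood operator, and $M_i^\lambda$ only sees frequencies $|\xi|\sim2^{-i}\lambda$. So \eqref{decay} and Littlewood--Paley theory prove the assertion for $p\ge2$.

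For $p_0<q<2$ we use the bootstrap argument of \cite{NSW}. Suppose that $M$ is bounded on $L^r$. The map $(g_i)\mapsto(M_i^\lambda g_i)$ has norm $O(\lambda^{-\alpha})$ on $L^q(\ell^q)$. It has norm $O(1)$ on $L^r(\ell^\infty)$, since $M_i^\lambda g\lesssim MM_{HL}g$. It therefore has norm $O(\lambda^{-\alpha})$ on $L^{r_1}(\ell^2)$, where $1/r_1=1/2+(1-q/2)/r$, and so $M$ is bounded on $L^{r_1}$. Starting from $r=2$, these exponents converge to $q$.
\end{proof}

We can now dispose of the case $p_0<3/2$. If $S$ is transversal at a smooth point where $\psi>0$, small balls show that $\sE_p=\infty$ for $p<3/2$. Otherwise $\Sigma_j=D\Sigma_j\cdot X_j$ wherever $w_j\neq0$. Here $X_j$ consists of the first two components of $A_j^{-1}\Sigma_j$; in case (B), $X_j(u)=u$. The $t$-derivative of the average over the patch is then
\[
-t^{-1}\int g(x-t\Sigma_j(u))\operatorname{div}(|w_j|X_j)\,du .
\]
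Thus $M_0$ is bounded on $L^1$, and Proposition \ref{removal} applies with $p_0=1$.

Next we pass to polynomials. A \emph{model measure of degree $D$} is the image $\nu$ of $\rho\one_Y\,du$ under a map $y^0+A(u,\phi(u))$. Here $0<\rho\lesssim1$ is a constant, $\phi$ is a polynomial of degree at most $D$, and $Y\subset[-2,2]^2$ is given by at most $D$ polynomial inequalities of degree at most $D$. The support of $\nu$ is required to lie in a fixed ball.

Let $\sE_p(\nu,\lambda)$ and $\sH_p(\nu,\lambda)$ be defined as before, but only with $E\supset B(0,1/\lambda)$ and $\eta\ge1/\lambda$. For Theorem \ref{excthm} we also need
\[
\sV_p(\nu,\lambda)^p:=\sup\ \eta^{-1}\sum_i\nu\{y'\in P_i,\ |y_3+s\cdot y'-\tau_i|\le\eta\}^p .
\]
The supremum is over $1/\lambda\le\eta\le1$, $|s|\le3$, all $\tau_i\in\R$, and all tilings $\{P_i\}$ of $\R^2$ by translates of a parallelogram.

\begin{thm}\label{single}
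Let $\nu$ be a model measure of degree $D$, and let $M_\lambda$ be formed with $\nu$. Then, with constants independent of $\nu$,
\[
\|M_\lambda\|_{p\to p}\lessapprox1+
\begin{cases}\sE_p(\nu,\lambda),&4/3<p\le2,\\ \sH_p(\nu,\lambda),&2\le p<\infty.\end{cases}
\]
If $A$ is the identity, $|\nabla\phi|\le1/10$ on a square containing $Y$, and $3/2\le p\le2$, then also $\|M_\lambda\|_{p\to p}\lessapprox1+\sV_p(\nu,\lambda)$.
\end{thm}

This implies Theorem \ref{main}. A measure of mass $O(\lambda^{-3})$ contributes a bounded operator to $M_\lambda$, so only $O(\log\lambda)$ patches matter. Cut them into squares of side $\lambda^{-\eps}$, and replace $\phi$ and $w_j$ by Taylor polynomials, with errors at most $\lambda^{-4}$. Then split according to the dyadic size of the new density, discarding the part where it is at most $\lambda^{-3}$.

In this way $M_\lambda$ is dominated by a bounded operator plus the operators of $O(\lambda^{3\eps})$ model measures, whose degree depends only on $\eps$. Each of them arises from a measure $\lesssim\mu$ by moving points by $O(\lambda^{-4})$ in the direction of $A_j(0,0,1)$. Its constants $\sE_p(\nu,\lambda)$ and $\sH_p(\nu,\lambda)$ are therefore bounded by multiples of those of $\mu$. The same holds for $\sV_p$ if $A_j$ is the identity. Now apply Proposition \ref{removal}.

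\section{Auxiliary results on definable functions}\label{aux}

``Definable'' refers to the o-minimal structure $\R_{\mathrm{an,exp}}$; see \cite{DM}. A set or function has \emph{bounded complexity} if it belongs to a definable family that does not depend on $\lambda$. The family, and all implicit constants, may depend on $\eps$, $K$ and the degrees involved. We use definable choice, and $C^k$ cell decomposition with a uniformly bounded number of cells. We also use that the integral of a semialgebraic function with respect to some of its variables, when it converges absolutely, is a definable function of the others \cite{CM}.

\begin{lemma}\label{oned}
Let $F$ be a bounded function of bounded complexity on an interval, and let $k\ge1$. There is a set $Z$ of $O(1)$ points, containing the endpoints and depending definably on the parameters, such that $|F^{(j)}(x)|\lesssim\|F\|_\infty\dist(x,Z)^{-j}$ for $j\le k$.
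\end{lemma}

\begin{proof}
Choose $Z$ so that on each complementary interval $F$ is $C^{k+1}$ and $F',\dots,F^{(k+1)}$ have constant signs. Then $|F^{(j)}|\ge|F^{(j)}(x)|$ on an interval of length $\dist(x,Z)$ on one side of $x$. Take a $j$-th order difference of $F$ there.
\end{proof}

Call a function \emph{steady} on a set if its modulus varies by at most a bounded factor there; the zero function is steady. Let $P\ne0$ be a polynomial of bounded degree on $[-2,2]^2$. Then $|P|\ge\lambda^{-C}\sup|P|$ off a set of measure $\lambda^{-K}$. So the rest of the square splits into $O(\log\lambda)$ dyadic level sets, on each of which $P$ is steady.

A \emph{strip} is a set
\[
\cS=\{(\gamma(s_2)+wv,\,s_2):\ s_2=s_2^0+\ell z,\ |v|,|z|\le1\},
\]
where $\gamma$ is a polynomial of bounded degree. We define $10\cS$ by $|v|,|z|\le10$.

\begin{lemma}\label{cells}
Let $\eps,K>0$.

(a) Let $F:[-2,2]^2\to[-1,1]^2$ have bounded complexity. Up to a set of measure $O(\lambda^{-K})$, the square is the disjoint union of $O(\lambda^\eps)$ sets of bounded complexity, on each of which $F$ is within $O(\lambda^{-K})$ of a polynomial map of bounded degree.

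(b) Let $Y\subset[-2,2]^2$ have bounded complexity. There are $O(\lambda^\eps)$ strips with $10\cS\subset Y$ and $w,\ell\ge\lambda^{-C}$, and functions $0\le\chi_\cS\le1$ supported in $\cS$ with bounded derivatives in $(v,z)$, such that
\[
\Bigl\|\one_Y-\sum\chi_\cS\Bigr\|_1\lesssim\lambda^{-K}.
\]
If to every $\gamma$ we assign boundedly many polynomials in $s_2$ of bounded degree, these can be made steady on $10\cS$.
\end{lemma}

\begin{proof}
It suffices to obtain $O(\lambda^{C\eps})$ pieces, with $C$ absolute and $\eps$ small. Let $K'=K+2$.

(a) Apply Lemma \ref{oned} in $s_1$. This divides the square into $O(1)$ definable bands $\beta_-(s_2)<s_1<\beta_+(s_2)$. Put $u=(s_1-\beta_-)/(\beta_+-\beta_-)$, and discard the points where $\beta_+-\beta_-$, $u$ or $1-u$ is less than $\lambda^{-K'}$. Cut the remaining range of $u$ into $O(\lambda^\eps\log\lambda)$ intervals, each of length at most $\lambda^{-\eps}$ times its distance from $\{0,1\}$. On each piece, $F$ is within $O(\lambda^{-\eps k})$ of a Taylor polynomial $\sum_{j<k}F_j(s_2)s_1^j$. The coefficients $F_j$ have bounded complexity and size $\lambda^{O(1)}$. Approximate them by the same one-dimensional procedure, with a larger $k$.

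(b) Up to a null set, $Y$ is a union of $O(1)$ bands. Subdivide in $s_2$ so that $W\le\beta_+-\beta_-<2W$ for a dyadic $W\ge\lambda^{-K'}$. Subdivide further, as in (a), so that $\beta_\pm$ are within $\lambda^{-3K'}$ of polynomials, and replace them by these. Take a smooth Whitney partition of unity in $u$, relative to $\{0,1\}$ and stopped at distance $\lambda^{-K'}$. A piece with centre $u_0$ and length $d$ is supported in $|s_1-\gamma(s_2)|\le w$, where $\gamma=\beta_-+u_0(\beta_+-\beta_-)$ and $w=2dW$. For this piece take a similar partition in $s_2$, relative to the endpoints of the interval and to the real parts of the complex zeros of the assigned polynomials. The products of these cut-offs have the required properties, if the Whitney ratios are small constants.
\end{proof}

The next lemma is a form of Yomdin's quantitative Sard theorem \cite{YC}.

\begin{lemma}\label{sard}
Let $Y$ be a compact semialgebraic subset of a fixed ball, and let $F$ be a rational map without poles on $Y$, both of bounded degree. If all minors of $DF$ are at most $A\ge1$ in modulus on $Y$, then $F(Y)$ is covered by $O(A)$ unit cubes.
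\end{lemma}

\begin{proof}
Let $\pi$ be a coordinate projection of rank $j$. Then $\pi F(Y)=\pi F(Y')$ for a semialgebraic set $Y'\subset Y$ of bounded degree and dimension at most $j$. Its $j$-dimensional volume is bounded, so $|\pi F(Y)|\lesssim A$ by the area formula. Hence, for a suitable translate of the unit grid, only $O(A)$ of the affine planes spanned by faces of grid cubes meet $F(Y)$. Each of these intersections has $O(1)$ components. If a cube meets $F(Y)$, then a face of least dimension meeting $F(Y)$ contains such a component.
\end{proof}

\begin{lemma}\label{kernel}
Let $q$ be a polynomial of bounded degree such that $|D^2q|$ and $\det D^2q$ are steady on $Q=[-3,3]^2$. Put
\[
\Lambda=1+\sup|D^2q|,\quad N^2=\Lambda+\sup|\det D^2q|,\quad \Gamma(u)=(\nabla q,\ q-u\cdot\nabla q).
\]
If $\chi$ has bounded derivatives and is supported in $[-2,2]^2\times\{|r|\sim1\}$, then for every $K$
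\[
\Bigl|\iint e^{ir(q(u)-u\cdot y'-y_3)}\chi(u,r)\,du\,dr\Bigr|\lesssim N^{-1}\bigl(1+\dist(y,\Gamma(Q))\bigr)^{-K}.
\]
\end{lemma}

\begin{proof}
Let $F(u)=q(u)-u\cdot y'-y_3$ and $d=\dist(y,\Gamma(Q))$. Then $d\lesssim|F|+|\nabla F|$ on $Q$, and the higher derivatives of $F$ are $O(\Lambda)$. Localize to a small square. If $\Lambda\lesssim1$, or if $|F|+|\nabla F|\gtrsim\Lambda$ on the square, integration by parts gives the bound $(\Lambda+d)^{-K-1}$. This suffices, since $N\lesssim\Lambda$.

Otherwise we may rotate so that $|\partial_2^2q|\sim\Lambda$, and $\partial_2F$ vanishes on a nearby curve $u_2=g(u_1)$. Stationary phase in $u_2$ leads to $\Lambda^{-1/2}\iint e^{ir\tilde F(u_1)}\tilde\chi\,du_1dr$, where $\tilde F(u_1)=F(u_1,g(u_1))$ and $\tilde\chi$ has bounded derivatives. As in \cite[Lemma 3.1]{IKM05}, $\tilde F''=\det D^2q/\partial_2^2q$. Thus $1+|\tilde F''|\sim N^2/\Lambda$, the higher derivatives of $\tilde F$ are $O(N^2/\Lambda)$, and $d\lesssim|\tilde F|+|\tilde F'|$. Now repeat the argument in $u_1$. In the stationary case we obtain $N^{-1}\int e^{irF(u^*)}\chi^*(r)\,dr$, with $\chi^*$ a bump function and $d\lesssim|F(u^*)|$.
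\end{proof}

\section{Oscillatory integral estimates}\label{osc}

We begin the proof of Theorem \ref{single}, for $4/3<p\le3$. Fix $\eps>0$ and a model measure $\nu$.

We have $\varphi_1\lesssim\varphi_1*\varphi^0$ for a Schwartz function $\varphi^0\ge0$ with compactly supported Fourier transform. So it suffices to estimate the operators $\sup_{1\le t\le2}|(\nu*\beta_{\lambda'})_t*g|$ with $\lambda'\le\lambda$, and we write $\lambda$ for $\lambda'$. Their kernels decay rapidly outside a fixed ball, so we need only estimate them on $L^p$ of a fixed ball. There a multiplier $m(t\xi)$ with $\|m\|_1\lesssim1$ gives a bounded maximal operator. We call such multipliers \emph{negligible}.

After a conic partition of unity, and up to permutations and sign changes of the coordinates, we may assume that $\xi=r(s,1)$ with $s\in[-2,2]^2$ and $\lambda/6\le r\le2\lambda$.

\subsection*{Decomposition of the multiplier}
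Let $K\ge2+4/\eps$ be an integer, and let $\Xi$ be the $K$-th derivative of $(1-4x^2)_+^{K'}$, with $K'\gg K$. Then $\Xi$ is semialgebraic, $\hat\Xi$ vanishes to order $K$ at $0$, and $\hat\Xi\ne0$ on $(0,2]$. Put
\[
B(s,\tau):=\int\Xi\bigl(\lambda(\tau-(s,1)\cdot y)\bigr)\,d\nu(y).
\]
This function is bounded, has bounded complexity, and vanishes for $|\tau|\ge C$. Moreover,
\[
\hat\Xi(r/\lambda)\,\hat\nu(r(s,1))=\lambda\int B(s,\tau)e^{-ir\tau}\,d\tau .
\]
Lemma \ref{oned}, applied in $\tau$, yields $O(1)$ definable points $\tau_j(s)$. Let $\chi_0$ be a semialgebraic cut-off of high finite smoothness, equal to $1$ near $0$. Inserting the factor
\[
\prod_j\bigl(1-\chi_0(\lambda^{1-\eps}(\tau-\tau_j(s)))\bigr)
\]
into the integral produces a negligible multiplier, by repeated integration by parts. In the remaining part, write $\tau=\tau_j(s)+\tau'$, with $\tau_j(s)$ the nearest of the points and $|\tau'|\lesssim\lambda^{\eps-1}$. By Minkowski's inequality we may fix $j$ and $\tau'$, at the cost of a factor $\lambda^\eps$. We are left with a smooth cut-off in $(r/\lambda,s)$ times
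\[
b(s)e^{-irq(s)},\qquad |b(s)|\le|B(s,q(s))|,
\]
where $b$ and $q$ are bounded functions of bounded complexity.

By Lemma \ref{cells}(a) we may restrict to a set on which $b$ and $q$ are polynomials, up to errors $O(\lambda^{-10})$. We replace them by these polynomials. We split the set further so that $b$, $q$, $\partial_1^2q$ and $\det D^2q$ are steady. Then we apply Lemma \ref{cells}(b), assigning to $\gamma$ the polynomials
\[
\gamma'',\qquad D^2q\bigl((1,0),(\gamma',1)\bigr),\qquad D^2q\bigl((\gamma',1),(\gamma',1)\bigr),
\]
evaluated on the curve $s_1=\gamma(s_2)$. All errors are negligible, and there are $O(\lambda^{C\eps})$ pieces $\chi_\cS\,b\,e^{-irq}$. Let $|b|\sim a$ on $10\cS$. If $a\le\lambda^{-3}$, the piece is negligible. Otherwise, since $|\partial_\tau B|\lesssim\lambda$,
\begin{equation}\label{big}
|B(s,q(s))|\gtrsim a>\lambda^{-3}\qquad\text{on }10\cS .
\end{equation}

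We normalize each piece. Replace $s_2$ by $z$. Subtract from $s_1$ the tangent line of $\gamma$ at $s_2^0$, and divide by $w':=\max\{w,\ell^2\sup|\gamma''|\}$. Replace $r$ by $r/\lambda$ and $q$ by $\lambda q$. This is a linear change of $\xi$. The dual change of $y$ commutes with dilations and multiplies volumes by $O(\lambda^3)$. With $\delta^2=w/w'$, the strip becomes
\[
s=(\gamma(z)+\delta^2v,\ z),\qquad \lambda^{-C}\le\delta\le1,
\]
where $\gamma(0)=\gamma'(0)=0$, $|\gamma''|\le1$, and $|\gamma''|\sim1$ if $\delta<1$.

The smooth dependence of the amplitude on $t$ is removed by the fundamental theorem of calculus. It remains to estimate $a\sup_{1\le t\le2}|T_tg|$, where
\[
\widehat{T_tg}=e^{-it\Phi}\vartheta\,\hat g,\qquad\Phi(\xi)=\xi_3\,q(\xi'/\xi_3).
\]
The symbol $\vartheta$ has bounded derivatives in $(v,z,\xi_3)$ and is supported where $|v|,|z|\le1$ and $\xi_3\sim1$.

\subsection*{Estimation of the pieces}
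We use the frame
\[
\be_1=\delta^2(1,0,0),\qquad\be_2(z)=\delta(\gamma'(z),1,0),\qquad\be_3(z)=(\gamma(z),z,1),
\]
for which $\delta\be_3'=\be_2$ and $\delta\be_2'=\gamma''\be_1$. Let $\Gamma:=\nabla\Phi(s,1)$ and $H_{ij}:=D^2\Phi(s,1)(\be_i,\be_j)$ for $i,j\le2$. In the variables $(v,z)$,
\[
H_{11}=q_{vv},\qquad H_{12}=\delta q_{vz},\qquad H_{22}=\delta^2q_{zz}-\gamma''q_v .
\]
By construction, $q$, $H_{11}$, $\det H$, $H_{12}(0,z)$ and $H_{22}(0,z)$ are steady on $10\cS$. Also
\begin{equation}\label{dv}
\partial_vH_{12}=\delta\,\partial_zH_{11},\qquad\partial_vH_{22}=\delta\,\partial_zH_{12}-\gamma''H_{11}.
\end{equation}
Derivatives of polynomials of bounded degree are controlled by their suprema. Considering $H_{11}$, $H_{12}$ and $H_{22}$ in turn, we therefore see that $|H|$ is steady too. Put
\[
L:=1+\sup|q|,\qquad\Lambda:=1+\sup|H|,\qquad N^2:=\Lambda+\sup|\det H|,
\]
so that $N\lesssim\Lambda\lesssim L\lesssim\lambda$.

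\begin{prop}\label{upper}
Let $4/3<p<4$ and $|\Omega|\lesssim\lambda^3$. For $g$ supported in $\Omega$,
\[
\Bigl\|\sup_{1\le t\le2}|T_tg|\Bigr\|_{L^p(\Omega)}\lessapprox L^{1/p}N^{|2/p-1|}\|g\|_p .
\]
\end{prop}

For $1\le k\le1/\delta$ let $U_{z,k}:=\{x:|x\cdot\be_i(z)|\le k^{i-1},\ i=1,2,3\}$. The boxes $U_{z,k}$ and $U_{z',k}$ are comparable if $|z-z'|\lesssim k\delta$. Let $h_*:=\sup|H_{12}(0,\cdot)|$.

\begin{lemma}\label{cover}
Let $I\subset[-5,5]$ be an interval of length $O(k\delta)$ containing $z_0$, and let $\Gamma_I:=\{\Gamma(v,z):|v|\le8,\ z\in I\}$.

(a) The set $[1,2]\cdot\Gamma_I$ is covered by $O(LN^2)$ translates of $U_{z_0,k}$.

(b) If $0<\varrho\lesssim1$ and $\varrho kh_*\lesssim\Lambda$, then $\Gamma_I$ is covered by $O(N^2)$ translates of $\varrho^{-1}U_{z_0,k}$.
\end{lemma}

\begin{proof}
Consider $t\Gamma$ as a polynomial in $t$, $v$ and $(z-z_0)/(k\delta)$, in coordinates in which $U_{z_0,k}$ is the unit cube. To estimate the minors of its derivative at a point, we may instead pair it with $\be_1$, $\be_2(z)/k$ and $(s,1)/k^2$, since this changes coordinates by a bounded unipotent matrix. As $D^2\Phi(s,1)$ annihilates $(s,1)$, the Jacobian matrix becomes, up to factors $t$,
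\[
\begin{pmatrix}q_v&H_{11}&kH_{12}\\ \delta q_z/k&H_{12}/k&H_{22}\\ q/k^2&0&0\end{pmatrix}.
\]
All entries are $O(L)$, because $k|H_{12}|\le|q_{vz}|$. The $2\times2$ minors are $\det H$ or $O(L\Lambda)$, and the determinant is $O(LN^2)$. Lemma \ref{sard} gives (a).

For (b) we need only the last two columns, multiplied by $\varrho$. By \eqref{dv}, $k|H_{12}|\lesssim kh_*+\Lambda$. So the entries are $O(\Lambda)$, and the minors are $O(N^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Fix a measurable function $t(x)\in[1,2]$ and let $Tg(x):=T_{t(x)}g(x)$. Since $|\Phi|\lesssim L$, Sobolev's inequality in $t$ gives $\|T\|_{2\to2}\lesssim L^{1/2}$. We shall prove that, for $g$ supported in $\Omega$,
\begin{align}
\|T^*g\|_4^4&\lessapprox L^3N^2\|g\|_\infty^2\|g\|_2^2,\label{dual}\\
\int_1^2\|T_tg\|_4^4\,dt&\lessapprox N^2\|g\|_\infty^2\|g\|_2^2.\label{ls}
\end{align}
The operator $L^{-1}\partial_tT_t$ has the same form as $T_t$. So \eqref{ls} implies that $\|Tg\|_4^4\lessapprox LN^2\|g\|_\infty^2\|g\|_2^2$. These are restricted type estimates for $T^*$ and $T$ on $L^4$, and interpolation with the $L^2$-bound proves the proposition.

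\emph{The square function.} Split $\vartheta$ smoothly into \emph{plates} $\theta$, given by $|z-z_\theta|\le\delta$ with $z_\theta\in\delta\mathbb Z$. Let $F_\theta$ be the corresponding parts of $F=T^*g$, respectively of $F=\chi(t)T_tg$. Here $\chi$ is a Schwartz function with $|\chi|\ge1$ on $[1,2]$ and $\hat\chi$ compactly supported. With $G_\theta:=|F_\theta|^2$,
\begin{equation}\label{gwz}
\|F\|_{L^4(\R^3)}^4\le C_{\eps'}\delta^{-\eps'}\Bigl\|\sum_\theta G_\theta\Bigr\|_{L^2(\R^3)}^2\qquad\text{for all }\eps'>0.
\end{equation}
This is the square function estimate of \cite{GWZ}. For cones over curves with $|\gamma''|\sim1$, with uniform constants, see \cite[Theorem 3.1, case $k=2$]{Sch}. It is trivial if $\delta=1$.

Write a frequency $\zeta$ as $\sum\zeta_i(z)\be_i(z)$, so that
\begin{equation}\label{zeta}
\delta\zeta_1'=-\gamma''\zeta_2,\qquad\delta\zeta_2'=-\zeta_3 .
\end{equation}
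On the spectrum of $G_\theta$ we have $|\zeta_i(z_\theta)|\lesssim1$. Decompose $G_\theta=\sum_\varrho G_\theta*\phi_{\theta,\varrho}$ smoothly according to $|\zeta_i(z_\theta)|\sim\varrho_i$, with $\varrho_1,\varrho_2,\varrho_3\lesssim1$ dyadic. We have
\[
\|G_\theta*\phi_{\theta,\varrho}\|_2\lesssim(\varrho_1\varrho_2\varrho_3)^{1/2}\|G_\theta\|_1,\qquad \|g\|_2\lesssim\lambda^{3/2}\|g\|_\infty .
\]
So the terms with $\min\varrho_i\le\lambda^{-10}$ obey \eqref{dual} and \eqref{ls}. At a logarithmic cost we may therefore fix $\varrho$.

Put $k:=\min\{\varrho_1/\varrho_2,\varrho_2/\varrho_3,1/\delta\}$ and $\varrho_*:=\varrho_1$. If this gives $k<2$, put $k=\varrho_*=1$ instead. Group the plates into blocks $I$ of $\lfloor k\rfloor$ consecutive ones. For fixed $\zeta$, the set where $|\zeta_i(z)|\sim\varrho_i$ for all $i$ consists of $O(1)$ intervals. By \eqref{zeta} they have length $O(k\delta)$. So the blocks are almost orthogonal in $L^2$.

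The boxes $\{|x\cdot\be_i(z_\theta)|\le1/\varrho_i\}$, $\theta\in I$, are comparable to each other. They contain a constant multiple of $W_I:=\varrho_*^{-1}U_{z_I,k}$, where $z_I$ is one of the $z_\theta$. Hence, for any $I'\subset I$ and $G_{I'}:=\sum_{\theta\in I'}G_\theta$,
\begin{equation}\label{block}
\Bigl\|\sum_{\theta\in I'}G_\theta*\phi_{\theta,\varrho}\Bigr\|_2^2\lesssim\|G_{I'}\|_1\,\sup_x\frac1{|W_I|}\int_{x+W_I}G_{I'} .
\end{equation}

To estimate these averages, introduce coordinates on a plate by $(s,1)=\be_3(z_\theta)+u_1\be_1+u_2\be_2(z_\theta)$. The plate lies in $[-2,2]^2$, and $[-3,3]^2$ lies in $\{|v|\le8,\ |z-z_\theta|\le3\delta\}$. The Hessian $D_u^2q$ differs from $H$ by a bounded shear. Thus Lemma \ref{kernel} applies to $tq$. It shows that the kernel of the part of $T_t$ belonging to $\theta$ decays rapidly, at the scale $U_{z_\theta,1}$, away from $t\Gamma_{[z_\theta-3\delta,z_\theta+3\delta]}$. Below, $\Gamma_I$ refers to the union of these intervals over $\theta\in I$.

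\emph{Proof of \eqref{dual}.} By Lemma \ref{cover}(a), the functions $F_\theta$, $\theta\in I$, depend on $x+W_I$ only on the values of $g$ on a common set of measure $\lessapprox LN^2|W_I|$, up to errors $O(\lambda^{-C}\|g\|_\infty)$ with $C$ arbitrary. By Plancherel's theorem and the $L^2$-bound for $T^*$, the supremum in \eqref{block}, with $I'=I$, is $\lessapprox L^2N^2\|g\|_\infty^2$. Since $\sum_I\|G_I\|_1\lesssim L\|g\|_2^2$, we obtain \eqref{dual}.

\emph{Proof of \eqref{ls}.} We integrate \eqref{gwz} in $t$. Let $C_0$ be a large constant. If $k=1$ or $\varrho_*kh_*\le C_0\Lambda$, we keep the blocks and put $k':=k$. Otherwise we subdivide them into blocks $I'$ of $k'\sim\Lambda/(\varrho_1h_*)$ plates, where $1\le k'\le k$.

We claim that the new blocks are almost orthogonal in $L^2(\R^4)$. On a plate, $\nabla\Phi\in\Gamma(0,z_\theta)+C\Lambda U_{z_\theta,1}$. So every space-time frequency $(\zeta,\omega)$ of $G_\theta$ satisfies
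\[
|\omega+\zeta\cdot\Gamma(0,z_\theta)|\lesssim\Lambda .
\]
On the set where $|\zeta_i(z)|\sim\varrho_i$ for all $i$, we have
\[
\delta\,\bigl|\partial_z\bigl(\zeta\cdot\Gamma(0,z)\bigr)\bigr|=|\zeta_1H_{12}(0,z)+\zeta_2H_{22}(0,z)|\gtrsim\varrho_1h_* ,
\]
because $\varrho_2\Lambda\le\varrho_1\Lambda/k\le\varrho_1^2h_*/C_0$. Thus $(\zeta,\omega)$ belongs only to plates from $O(1)$ intervals of length $O(k'\delta)$, which proves the claim.

In all cases $\varrho_*k'h_*\lesssim\Lambda$. By Lemma \ref{cover}(b), $t\Gamma_{I'}$ is covered by $O((1+|t|)^3N^2)$ translates of $W_I$. As before, the supremum in \eqref{block} is $\lessapprox|\chi(t)|^2(1+|t|)^CN^2\|g\|_\infty^2$. Also $\sum_{I'}\|G_{I'}\|_1\lesssim|\chi(t)|^2\|g\|_2^2$. Integration in $t$ gives \eqref{ls}.
\end{proof}

\section{Sharpness of the estimates for the pieces}\label{sharp}

\begin{prop}\label{lower}
For every piece satisfying \eqref{big},
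\[
aL^{1/p}N^{|2/p-1|}\lesssim\lambda^{C\eps}
\begin{cases}\sE_p(\nu,\lambda),&1\le p\le2,\\ \sH_p(\nu,\lambda),&p\ge2.\end{cases}
\]
If the coordinates were not permuted in Section \ref{osc}, then $\sE_p$ may be replaced by $\sV_p$.
\end{prop}

\begin{proof}
Use the coordinates $u$ on the plate with $z_\theta=0$, and the dual coordinates $y$, in which $U_{0,1}$ is the unit cube. In terms of the original variables, $y_3$ is $\lambda(s^0,1)\cdot y$ with $|s^0|\le3$, and all three coordinates are $O(\lambda|y|)$. So the test sets used below are admissible.

Let $Q=[-3,3]^2$ and $R=\lambda^\eps$. By \eqref{big} and continuity, $B(u,q(u))$ has constant sign. For a bump function $\chi\ge0$ supported in $[-2,2]^2$ it follows that
\[
a\lesssim\int|G|\,d\nu,\qquad G(y):=\int\chi(u)\,\Xi\bigl(q(u)-u\cdot y'-y_3\bigr)\,du .
\]
Write $\Xi$ as a Fourier integral. Its part with frequencies $|r|\sim2^i$ has a symbol of size $O(2^{-|i|K})$, and we apply Lemma \ref{kernel} to $2^iq$. Summing over $i$, we get
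\[
|G(y)|\lesssim N^{-1}\bigl(1+\dist(y,\Gamma(Q))\bigr)^{2-K}.
\]
Since $R^{2-K}\le\lambda^{-4}$, we conclude that, for large $\lambda$,
\begin{equation}\label{mass}
\nu(X)\gtrsim aN,\qquad X:=\Gamma(Q)+B(0,R).
\end{equation}
By Lemma \ref{sard}, $\Gamma(Q)$ is covered by $O(N^2)$ unit cubes.

\emph{Slabs.} The set $X$ lies in the slab $|y_3-q(0)|\le CR\Lambda$. Since $q$ is steady and $\Lambda\le N^2$,
\[
\sH_p(\nu,\lambda)\gtrsim aN\bigl(L/(R\Lambda)\bigr)^{1/p}\ge R^{-1/p}aL^{1/p}N^{1-2/p}.
\]

\emph{Ellipsoids.} Let $X':=\Gamma(Q)+B(0,2R)$, $m(y):=\nu(B(y,R))$ and $E:=B(0,2R)$. Then $|X'|\lesssim R^3N^2$ and $\int_{X'}m\gtrsim R^3aN$. Moreover, $M_0\one_E(ty)\ge m(y)$ for $t\in[1,2]$. By H\"older's inequality,
\begin{equation}\label{each}
\int_{tX'}(M_0\one_E)^p\gtrsim R^3a^pN^{2-p},\qquad1\le t\le2 .
\end{equation}
We claim that, for every $x$, the set of $t\in[1,2]$ with $x\in tX'$ has measure $O(R/L)$. We may assume that $L\gg R$, so that $|q|\sim L$. If $x\in tX'$, then for some $u\in Q$
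\[
x\cdot(u,1)=tq(u)+O(R),\qquad x'=t\nabla q(u)+O(R).
\]
So the function $F(u):=x\cdot(u,1)/q(u)$ satisfies $|F(u)-t|+|\nabla F(u)|\lesssim R/L$ at this point. The claim follows from Lemma \ref{sard}, applied to $LF/R$ on the set where $|\nabla F|\le CR/L$. Integrating \eqref{each} in $t$, we obtain $a^pN^{2-p}\lesssim(R/L)\,\sE_p(\nu,\lambda)^p$.

\emph{Columns.} Tile the $y'$-plane by squares of side $R$. The set $X$ meets $O(N^2)$ of the columns over them. If $y\in X$ lies over the square with centre $x'$, then $y_3=F(u)+O(R)$, where $F(u)=q(u)-u\cdot x'$ and $u$ is a point with $|\nabla F(u)|\lesssim R$. By Lemma \ref{sard}, these values of $y_3$ lie in $O(R)$ unit intervals. Hence \eqref{mass} and H\"older's inequality give
\[
aN\lesssim R\,N^{2-2/p}\lambda^{-1/p}\,\sV_p(\nu,\lambda).
\]
This suffices, because $L\lesssim\lambda$.
\end{proof}

Propositions \ref{upper} and \ref{lower} prove the first assertion of Theorem \ref{single} for $p\le3$. For the assertion about $\sV_p$, choose the conic partition so that the coordinates are permuted only where $|\xi'|\ge|\xi_3|$. Slabs with such normals are transversal to the graph, so that $a\lesssim1/\lambda$. These pieces have norm $\lessapprox\lambda^{3/p-2}\le1$.

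\begin{proof}[Proof of Theorem \ref{single} for $p>3$]
The operator $M_\lambda$ is monotone in $\nu$. By Lemma \ref{cells}(b) we may thus assume that $Y$ is a strip on which $\partial_1^2\phi$ is steady. Let $\phi_0(z)$ and $\phi_1(z)$ be the values of $\phi$ and $\partial_1\phi$ on the curve $v=0$. We may also assume that $\gamma''$, $\phi_0''$, $\phi_1'$ and $\phi_0'''\gamma''-\phi_0''\gamma'''$ are steady.

Let $F(v,z)$ be any linear combination of $u_1$, $u_2$ and $\phi$, and let $W$ be its oscillation on the strip. We claim that, at every point,
\begin{equation}\label{three}
W\lesssim\sum_{1\le i+j\le3}|\partial_v^i\partial_z^jF| .
\end{equation}
Write $F=F_0(z)+vF_1(z)+F_2(v,z)$, with $F_2$ divisible by $v^2$. Since $F_{vv}$ is steady, $\|F_2\|_\infty\lesssim|F_{vv}|$ at every point. Since $F_1'$ is steady, $\|F_1\|_\infty\lesssim|F_1|+|F_1'|$ at every point. The function $F_0''$ is a linear combination of $\gamma''$ and $\phi_0''$. So either $\gamma''=0$ and $F_0''$ is steady, or $(F_0''/\gamma'')'$ is steady. In both cases $\|F_0'\|_\infty\lesssim|F_0'|+|F_0''|+|F_0'''|$ at every point. Using these three bounds in turn gives \eqref{three}.

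Consider a slab with parameters $\omega,\tau,\eta$ that meets the support of $\nu$, and let $W$ be the width of the support in the direction $\omega$. By \eqref{three} and van der Corput's sublevel set estimate, the slab has measure $\lesssim\|\nu\|(\eta/\eta')^{1/3}$, where $\eta'=\eta+W$. The slab with parameters $\omega,\tau,\eta'$ contains the whole support. Therefore
\[
\sH_3(\nu,\lambda)^3\,\|\nu\|^{p-3}\lesssim\sH_p(\nu,\lambda)^p .
\]
It remains to interpolate the case $p=3$ with $\|M_\lambda\|_{\infty\to\infty}\lesssim\|\nu\|\lesssim1$.
\end{proof}

The proof of Theorem \ref{main} is now complete.

\section{Explicit exponents}\label{expl}

\begin{proof}[Proof of Theorem \ref{excthm}]
The lower bound is proved in \cite{BIM}. Let $d:=n-1$ and $p:=\max\{3/2,2n_e/(n_e+1)\}$. Then $p<2$, and
\begin{equation}\label{exps}
\frac{2p-2}{d}+\frac{2-p}{k}\ge2-p,\qquad p\ge\frac{2n}{n+2}.
\end{equation}
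By Section \ref{red} it suffices to show that $\sV_p(\mu,\lambda)\lessapprox1$.

Let $\Omega$ be a small square around $0$ containing the projection of the support of $\psi$. Subscripts on $\phi$ and $F$ denote derivatives. We have $|\phi_{22}|\sim1$, so $x_1$ and $r=\phi_2$ are coordinates on $5\Omega$. Let $\Psi(x_1,r)$ be $\phi_1$ in these coordinates. The form of the principal part shows that $\nabla\Psi(0)=0$ and $\partial_{x_1}^d\Psi(0)\neq0$.

In the coordinates of \eqref{exc}, $\Psi$ has principal part $c_5y_1^d+c_6y_2^k$ with $c_5c_6\ne0$. Its height $h$ thus satisfies $1/h=1/d+1/k<1$. By \cite[Theorem 1.1]{IM}, the Fourier transform of a smooth measure on a small piece of the graph of $\Psi$ is $O((1+|\xi|)^{-1/h}\log(2+|\xi|))$. Fourier inversion gives, uniformly in $b$ and $\tau$,
\begin{equation}\label{sub}
|\{x\in5\Omega:|\Psi+br-\tau|\le w\}|\lesssim w^{1/d+1/k}\log(2+1/w).
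\end{equation}

Fix $\eta,s,P_i,\tau_i$ as in the definition of $\sV_p$, and put $F=1+\phi+s\cdot x$. Since every parallelogram is comparable to one with two vertical sides, we may assume that the $P_i$ are translates of $\{|x_1|\le\ell_1,\ |x_2-bx_1|\le\ell_2\}$. At a logarithmic cost, we may consider only the sets
\[
Z_i=\{x\in P_i\cap\Omega:\ |F-\tau_i|\le\eta,\ |F_2|\sim\varsigma\}
\]
for one dyadic $\varsigma$ with $\eta^{1/2}\le\varsigma\lesssim1$. For the smallest $\varsigma$, read $|F_2|\lesssim\varsigma$. The vertical sections of $Z_i$ have measure $\lesssim\min\{\ell,\ell_2\}$, where $\ell:=\eta/\varsigma$.

The sets with $|Z_i|\le\eta^2$ contribute $O(\eta)$ to $\sum|Z_i|^p$. So we may also restrict to those $Z_i$ whose projection to the $x_1$-axis has measure $\sim\rho$, for one dyadic $\rho\gtrsim\eta^2$. If $J$ is their number, we must show that
\begin{equation}\label{goal}
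J\rho^p\min\{\ell,\ell_2\}^p\lessapprox\eta .
\end{equation}
By definable choice, $Z_i$ contains a $C^1$ graph $x_2=g_i(x_1)$ over an interval $I_i$ of length $\sim\rho$, along which $F$, $F_2$ and $g_i-bx_1$ are monotone. Let $c$ be a small constant depending on $\Omega$.

\emph{Case 1: $\ell_2\le c\varsigma$.} On at least half of $I_i$, the derivatives of these three functions along the graph are $O(\eta/\rho)$, $O(\varsigma/\rho)$ and $O(\ell_2/\rho)$, respectively. With $\partial_b:=\partial_1+b\partial_2$ it follows that, at these points,
\[
|\partial_bF|\lesssim w:=(\eta+\varsigma\ell_2)/\rho,\qquad|\partial_bF_2|\lesssim\varsigma/\rho .
\]
Also $|\partial_bF_{22}|\lesssim1+|b|\lesssim1/\rho$, because the graph stays in $\Omega$. By Taylor's formula, the vertical $\ell_2$-neighbourhoods of these parts of the graphs lie in
\[
X:=\{x\in5\Omega:\ |\partial_bF|\le Cw,\ |F_2|\le C\varsigma\}.
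\]
They have bounded overlap, so $J\rho\ell_2\lesssim|X|$.

Each of them meets a line of slope $b$ in a set whose projection has measure $\gtrsim\rho$. We have $|\partial_b^n\phi|\gtrsim1$ for small $b$, and $|\partial_b^2\phi|\gtrsim1$ otherwise. Hence $\rho\lesssim w^{1/d}$.

Next, $\partial_bF=\Psi+br+\mathrm{const}$, and on $X$ the variable $r$ lies in an interval of length $O(\varsigma)$. So $|X|\lesssim\varsigma w^{1/d}$. Take the geometric mean of this bound and \eqref{sub}, with weights $p-1$ and $2-p$. For $w\le1$ we get, by \eqref{exps},
\[
\rho^{2p-3}|X|\lessapprox\varsigma^{p-1}w^{(2p-2)/d+(2-p)/k}\le\varsigma^{p-1}w^{2-p}.
\]
For $w>1$ the resulting inequality follows from $|X|\lesssim\varsigma$. Consequently,
\[
J\rho^p\lessapprox\varsigma^{p-1}(w\rho)^{2-p}/\ell_2=\varsigma(\ell+\ell_2)^{2-p}/\ell_2 .
\]
This implies \eqref{goal}, since $(\ell+\ell_2)^{2-p}\min\{\ell,\ell_2\}^p\lesssim\ell\ell_2$.

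\emph{Case 2: $\ell_2>c\varsigma$.} The set $\{|F_2|\lesssim\varsigma\}$ has vertical width $O(\ell_2)$, so the intervals $I_i$ have bounded overlap. If $\varsigma\gtrsim1$, then \eqref{goal} follows at once. Otherwise $s_2$ is small, and $F(x_1,\cdot)$ has a critical value $\tilde F(x_1)$ with $\tilde F'=\Psi(x_1,-s_2)+s_1$. Thus $|\tilde F^{(n)}|\sim1$.

On $I_i$ we have $|\tilde F-\tau_i|\lesssim\varsigma^2$. Hence $\rho\lesssim\varsigma^{2/n}$, and $|\tilde F'|\lesssim\varsigma^2/\rho$ on half of $I_i$. It follows that $J\rho\lesssim(\varsigma^2/\rho)^{1/d}$. Since $\ell^p\le\eta\varsigma^{p-2}$ and $p-1>1/d$,
\[
J\rho^p\ell^p\lesssim\eta\,\varsigma^{p-2+2/d}\rho^{p-1-1/d}\lesssim\eta\,\varsigma^{p-2+2p/n}\lesssim\eta ,
\]
by \eqref{exps}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nontr}]
We show that $\sH_2(\mu)<\infty$. After a rotation, $S$ is parametrized by $y^0+(u,\phi(u))$, where $y^0_3=0$, $\phi(0)=0$ and $\nabla\phi(0)=0$. A slab whose normal is not close to vertical has measure $O(\eta)$, which suffices. Any other slab is contained in a set
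\[
|\phi(u)-s\cdot u-\tau'|\lesssim\eta,\qquad\text{where }|\tau|\lesssim\varkappa:=|s|+|\tau'| .
\]
We may assume that $\varkappa\gg\eta$. The \L ojasiewicz gradient inequality, applied to $\phi$ and to its first derivatives, gives $|\phi|\lesssim|\nabla\phi|\lesssim|D^2\phi|$ near $0$. At every point of the slab we therefore have
\[
\varkappa\lesssim|\nabla\phi-s|+|D^2\phi| .
\]
So, in one of three fixed directions, the first or second derivative of $\phi-s\cdot u$ has modulus $\gtrsim\varkappa$. On each line, such a condition defines $O(1)$ intervals, by o-minimality. Van der Corput's sublevel set estimate now bounds the measure of the slab by $C(\eta/\varkappa)^{1/2}$, and Theorem \ref{main} applies.
\end{proof}

\end{document}
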